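\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\avg}[1]{\big\langle\!\big\langle#1\big\rangle\!\big\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title{The optimal rate of quantum ergodicity\\ on quantum graphs}
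\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study eigenfunctions of the Laplacian on large metric graphs with rationally independent edge lengths. If the vertex scattering amplitudes are polynomially small and the classical dynamics has a spectral gap, we prove the Feingold--Peres formula: the quantum variance is asymptotic to twice the integrated classical autocorrelation function, divided by the Heisenberg time. The same method shows that the local spectral statistics are those of the Gaussian orthogonal ensemble, which is the Bohigas--Giannoni--Schmit conjecture for these graphs. The results apply to explicit Laplacians on complete graphs and on expanders of growing degree. We also obtain them for quantum maps with a random kick.
\end{abstract}

\section{Introduction}

By the quantum ergodicity theorem \cite{Shn74,Zel87,Col85}, the expectation values of an observable in the eigenstates of a classically ergodic system converge in mean square to its classical average. The mean square deviation is called the quantum variance. For Anosov flows Zelditch \cite{Zel94} and Schubert \cite{Sch06} bounded it by $C\abs{\ln\hbar}^{-1}$; see \cite{Non26} for a recent survey of the subject. For a typical strongly chaotic system with time reversal symmetry the expected answer is much smaller. The prediction of Feingold and Peres \cite{FP86} and of Eckhardt et al.\ \cite{EFK95} is
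\begin{equation}\label{eq:FP}
\text{quantum variance}\sim\frac{2}{T_H}\int_{-\infty}^\infty C(t)\,\ud t ,
\end{equation}
where $C(t)$ is the classical autocorrelation function and $T_H$ is the Heisenberg time. On a surface $T_H$ is of order $\hbar^{-1}$, and the corresponding bound for single eigenfunctions is a conjecture of Rudnick and Sarnak \cite{RS94}. The difficulty is that \eqref{eq:FP} depends on the dynamics at times of order $T_H$, whereas Egorov's theorem stops at logarithmic times.

Our aim is to prove \eqref{eq:FP}, with its constant, for a class of quantum graphs. These have been a standard model of quantum chaos since the work of Kottos and Smilansky \cite{KS99}.

Take a finite simple graph with $B$ edges. Give each edge $e$ a length $L_e$, normalised so that the mean length is $1$. To each vertex $v$ assign a real symmetric orthogonal matrix $\sigma^{(v)}$, indexed by the edges at $v$. The operator is $-\ud^2/\ud x^2$ on the edges, with the selfadjoint vertex conditions
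\[
(1-\sigma^{(v)})\Psi(v)=0,\qquad (1+\sigma^{(v)})\Psi'(v)=0 .
\]
Here $\Psi(v)$ and $\Psi'(v)$ are the vectors of boundary values and outgoing derivatives at $v$. Denote the positive eigenvalues by $k_j^2$, and let $\psi_j$ be any orthonormal system of corresponding eigenfunctions. The $k_j$ have mean density $T_H/2\pi$, where $T_H=2B$.

The classical dynamics is the Markov chain on the $2B$ directed edges in which a particle arriving at $v$ along $e$ leaves along $e'$ with probability $(\sigma^{(v)}_{e'e})^2$. Let $\mathsf M$ be its doubly stochastic transition matrix. We fix $\delta_0,C_0>0$ and assume:
\begin{itemize}
\item[(A1)] all entries of all $\sigma^{(v)}$ have modulus at most $B^{-\delta_0}$;
\item[(A2)] on functions of mean zero, $1-\mathsf M$ has an inverse of $\ell^2$-norm at most $C_0$;
\item[(A3)] the lengths lie in $[C_0^{-1},C_0]$ and are linearly independent over $\mathbb Q$.
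\end{itemize}
As observables we take real functions $f$ that are constant on each edge. Put $\bar f=B^{-1}\sum_eL_ef_e$, and regard $F=L(f-\bar f)$ as a function on directed edges. The integrated autocorrelation function is
\begin{equation}\label{eq:GK}
V(f)=\frac1{2B}\big\la F,\big(2(1-\mathsf M)^{-1}-1\big)F\big\ra=\frac1{2B}\sum_{t\in\Z}\la F,\mathsf M^{\abs t}F\ra ,
\end{equation}
where the series is summed in the sense of Abel.

\begin{thm}\label{thm:rate}
There is a function $\eta(B)\to0$, depending only on $\delta_0$ and $C_0$, such that for every graph satisfying {\rm(A1)--(A3)} and every $f$ with $B^{-1}\sum_ef_e^2\le1$,
\begin{equation}\label{eq:main}
\limsup_{K\to\infty}\bigg\lvert\frac1{\#\{k_j\le K\}}\sum_{k_j\le K}\abs{\la\psi_j,f\psi_j\ra-\bar f}^2-\frac{2V(f)}{T_H}\bigg\rvert\le\frac{\eta(B)}{T_H}.
\end{equation}
Moreover, for every integer $p\ge1$ there is a constant $C_p=C_p(\delta_0,C_0)$ with
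\begin{equation}\label{eq:moments}
\limsup_{K\to\infty}\frac1{\#\{k_j\le K\}}\sum_{k_j\le K}\abs{\la\psi_j,f\psi_j\ra-\bar f}^p\le C_p\,T_H^{-p/2}.
\end{equation}
\end{thm}

By \eqref{eq:moments}, the bound $T_H^{-1/2+\epsilon}$ of Rudnick--Sarnak type holds outside a set of eigenfunctions whose upper density is smaller than any power of $1/B$.

For examples, take a $d$-regular graph with $d\ge B^{2\delta_0}$ whose adjacency matrix $\mathsf A$ has second largest eigenvalue at most $(1-\kappa)d$. Let each $\sigma^{(v)}$ be a symmetric Hadamard matrix divided by $\sqrt d$; these exist when $d$ is a power of $2$. Then $\mathsf M=\mathsf o\mathsf t^*$, where $\mathsf o,\mathsf t$ are the isometries that pull functions on vertices back by the origin and terminus maps. Since $\mathsf t^*\mathsf o=\mathsf A/d$, we have $(1-\mathsf M)^{-1}=1+\mathsf o(1-\mathsf A/d)^{-1}\mathsf t^*$, and (A2) holds with $C_0=1+1/\kappa$. The complete graphs on $2^j+1$ vertices are included. Real symmetric equi-transmitting matrices \cite{HSW07} work as well, since they change $\mathsf M$ by $O(1/d)$ in norm.

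Formulas of the shape \eqref{eq:FP} are known for some arithmetic systems, with arithmetic corrections \cite{LS04,KR05,SZ19}. The optimal rate is also known for Wigner matrices \cite{CES21}, in which all entries are random. For quantum graphs the variance was calculated by Gnutzmann, Keating and Piotet \cite{GKP10}, using a supersymmetric field theory that is not rigorous. Quantum ergodicity has been proved for several families of graphs \cite{BKS07,BW16,AISW21}, and the rate obtained in \cite{BW16} is logarithmic. It fails for star graphs with Kirchhoff conditions \cite{BKW04}, where the reflection amplitudes are close to $-1$. To our knowledge, Theorem \ref{thm:rate} is the first proof of \eqref{eq:FP} for deterministic Laplacians without arithmetic structure.

The method also determines the eigenvalue statistics.

\begin{thm}\label{thm:BGS}
Let $k$ be uniformly distributed in $[0,K]$. As $K\to\infty$, the point process $\{T_H(k_j-k)/2\pi\}_j$ converges in law. Along any sequence of graphs satisfying {\rm(A1)--(A3)} with $B\to\infty$, these limits converge in law to the process $\mathrm{Sine}_1$, the bulk limit of the Gaussian orthogonal ensemble with unit density.
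\end{thm}

This is the conjecture of Bohigas, Giannoni and Schmit \cite{BGS84} for these graphs. Tanner \cite{Tan01} proposed the classical spectral gap as the relevant condition, and supersymmetric derivations were given in \cite{GA04,PW14}.

We do not prove \eqref{eq:FP} on manifolds. Graphs of bounded degree are not covered either, because (A1) forces the degrees to grow like a power of $B$.

The average over $k$ makes the phases $\ue^{\ui kL_e}$ independent \cite{BG00,BW10}. We start with all edges cut open, and close them one at a time in random order. The scattering matrix of the edges that remain open is then a martingale, by the mean value property that underlies Lloyd's model \cite{Llo69}. The associated classical chain undergoes a noisy Gaussian elimination, which we control by adapting the matrix martingale argument of Kyng and Sachdeva \cite{KyS16}. The main new step is an estimate for multilinear forms along this process. It shows that the amplitudes on the closed edges become Gaussian. Since the last open edges are a random sample of all edges, their scattering and time delay matrices acquire the unitary invariance familiar from random matrix theory \cite{BFB97}. Both theorems follow from this invariance.

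Section \ref{sec:prel} sets up the closing process and proves the estimates for it. Section \ref{sec:proofs} contains the proofs of Theorems \ref{thm:rate} and \ref{thm:BGS}, and Section \ref{sec:maps} treats quantum maps.

\section{Preliminaries}\label{sec:prel}

We work with the following matrix model. There are $N$ sites, $r\in\{1,2\}$, $n=rN$, and $\C^n$ is the sum of one copy of $\C^r$ for each site. Let $S$ be a symmetric unitary $n\times n$ matrix with $r\times r$ blocks $S_{xy}$. We write $\norm\cdot$ for Hilbert--Schmidt norms and $\norm\cdot_\op$ for operator norms. On the space $\cD$ of block diagonal matrices define
\[
(\Phi Y)_x=\sum_yS_{xy}Y_yS_{xy}^* .
\]
This is a contraction. Both $\Phi$ and $\Phi^*$ fix the identity, so they preserve the traceless subspace $\cD^0$. Let $g$ be the inverse of $1-\Phi$ on $\cD^0$, extended by $0$ on the identity. We assume, for some $0<\delta\le1/4$, that
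\begin{equation}\label{eq:H}
\norm{S_{xy}}\le N^{-2\delta}\quad\text{for all }x,y,\qquad \norm g_\op\le C_0 .
\end{equation}
Let $L$ be diagonal with scalar blocks $L_x\in[C_0^{-1},C_0]$ and $\Tr L=n$. Let $D$ have scalar blocks $\ue^{\ui\theta_x}$, where the $\theta_x$ are independent and uniform on $\R/4\pi\Z$. Thus $D^{1/2}$ is defined, and its signs are independent of $D$. Constants depend only on $\delta$, $C_0$ and the order of the moments considered, and $N$ is taken large.

The \emph{levels} $\kappa_j$ are the real zeros of $\det(1-\ue^{\ui\kappa L}DS)$, listed with multiplicity. For each $j$ let $c_j$ be a unit vector in the corresponding kernel. Any measurable choice is allowed, and no orthogonality is required. We put
\[
\avg{G_j}=\frac{2\pi}n\,\E\sum_{\kappa_j\in[0,1]}G_j .
\]

\subsection*{Open systems}

Let $I$ be a set of sites, called open, and put $d=r\abs I$. A \emph{wave} is a vector $c\in\C^n$ with $c_x=\ue^{\ui\theta_x}(Sc)_x$ for all $x\notin I$. Write $\mathsf B$ for the compression of $DS$ to the closed sites. Almost surely $1-\mathsf B$ is invertible. Each $v\in\C^d$ then extends uniquely to a wave $W_Iv$, and $S_Iv=(SW_Iv)|_I$ defines a symmetric unitary matrix $S_I$. If $c$ is a wave, then so is $\overline{Sc}$. Hence
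\begin{equation}\label{eq:TR}
SW_I=\overline{W_I}\,S_I .
\end{equation}
In particular the \emph{real waves}, those with $Sc=\bar c$, are the vectors $W_IS_I^{-1/2}y$ with $y\in\R^d$. Here $S_I^{1/2}$ is a symmetric unitary square root. Averaging over a common shift of the closed phases, and using $\sum_{t\ge0}\mathsf B^t(1-\mathsf B\mathsf B^*)\mathsf B^{*t}\le1$, we obtain
\begin{equation}\label{eq:WW}
\E\,W_IW_I^*\le1 .
\end{equation}

For a Hermitian matrix $Q$ put $Q_I=W_I^*QW_I$, and write $H_I=W_I^*W_I$. If $Y\in\cD$, the closed sites cancel in $Y-S^*YS$, so that
\begin{equation}\label{eq:cob}
(Y-S^*YS)_I=Y|_I-S_I^*\,Y|_I\,S_I .
\end{equation}
Finally, put $\hat S=D|_I^{1/2}S_ID|_I^{1/2}$ and $\hat Q=D|_I^{-1/2}Q_ID|_I^{1/2}$. Let $o$ be chosen uniformly from an orthonormal eigenbasis of $\hat S$, and set
\[
\lambda=\frac dn\,o^*\hat Lo .
\]
By \eqref{eq:WW} we have $\E\lambda\le1$. A level $\kappa_j$ is called \emph{visible} if $1-\mathsf B$ is invertible for the phases $\theta+\kappa_jL$.

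\begin{lem}\label{lem:count}
We have $\avg1=1$. If $F\ge0$ depends only on the closed phases, then
\begin{equation}\label{eq:count1}
\avg{1_{\mathrm{visible}}\,\frac{\abs{c_j|_I}^2}{c_j^*Lc_j}\,F(\theta+\kappa_jL)}=\frac dn\,\E F .
\end{equation}
If $G\ge0$ is a function of lines in $\C^n$, then
\begin{equation}\label{eq:count2}
\avg{1_{\mathrm{visible,\ simple}}\,G(c_j)}=\E\big[\lambda\,G(W_ID|_I^{1/2}o)\,;\ \text{the eigenvalue of $o$ is simple}\big].
\end{equation}
\end{lem}

\begin{proof}
Replace $\theta$ by $\theta+\kappa L$. Then $\hat S(\kappa)$ is meromorphic in $\kappa$ and unitary for real $\kappa$, so its eigenphases $\vartheta_1,\dots,\vartheta_d$ can be chosen real analytic. The visible levels are the solutions of $\vartheta_i(\kappa)\in2\pi\Z$, apart from a discrete set of $\kappa$ that depends only on the closed phases. Differentiating the eigenvalue equation gives
\begin{equation}\label{eq:HF}
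\vartheta_i'=c^*Lc/\abs{c|_I}^2>0
\end{equation}
for the corresponding wave $c$. If several branches coincide identically, this holds for every vector in their common eigenspace.

Adding $t$ to all open phases shifts every $\vartheta_i$ by $t$ and preserves the law of $\theta$. Integrate over $t$ and substitute $t=-\vartheta_i(\kappa)$. Since $\theta+\kappa L$ has the same law as $\theta$, this gives \eqref{eq:count1} and \eqref{eq:count2}. The same calculation with all sites open gives $\avg1=\Tr L/n=1$.
\end{proof}

\subsection*{Closing the sites in random order}

Order the sites uniformly at random, independently of $\theta$, and let $I_m$ consist of the last $m$ of them. We call the system with open set $I_m$ \emph{stage} $m$, and write $S_m,Q_m,H_m,\Phi_m,g_m$ for its data. When discussing a single step we drop the index $m$ and mark the next stage by a prime. We write $\E'$ for the conditional expectation over that step.

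In one step a uniformly chosen $b\in I$ is closed. With $I'=I\setminus\{b\}$, $s=S_{bI'}$ and $Z=(\ue^{-\ui\theta_b}-S_{bb})^{-1}$, the extension map from $I'$ to $I$ and the new scattering matrix are
\begin{equation}\label{eq:step}
Wv=(v,Zsv),\qquad S'_{ac}=S_{ac}+S_{ab}ZS_{bc}.
\end{equation}
Suppose $\norm{S_{bb}}\le1/2$. Then $Z=\sum_{t\ge0}\ue^{\ui(t+1)\theta_b}S_{bb}^t$ is bounded, and averaging over $\theta_b$ gives
\begin{equation}\label{eq:Z}
\E Z=0,\qquad \E\,Z\otimes Z=0,\qquad \E\,ZYZ^*=\sum_{t\ge0}S_{bb}^tYS_{bb}^{*t}.
\end{equation}
Let $\iota_a^+:\C^r\to\C^d$ be the inclusion of the block $a$, and let $\iota_a^-=S^*\iota_a^+$. Let $E_b$ be the projection onto the sum of the ranges of $\iota_b^+$ and $\iota_b^-$. It is comparable to $\iota_b^+\iota_b^{+*}+\iota_b^-\iota_b^{-*}$. Regarding $Zs$ as an operator on $\C^d$, we have
\begin{equation}\label{eq:X}
X:=WW^*-1=Zs+s^*Z^*+(Zss^*Z^*-\iota_b^+\iota_b^{+*}).
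\end{equation}
Thus $X$ is bounded and $X=E_bXE_b$. Since $ss^*=1-S_{bb}S_{bb}^*$, \eqref{eq:Z} shows that $X$ has mean zero in $\theta_b$.

Put $P_{ac}=\norm{S_{ac}}^2$. This matrix is symmetric with row sums $r$. Define
\[
\eps_m=m^{-\delta},\qquad \gamma_m=C_1\big((m/N)^{1/2}+m^{-\delta/2}\big),
\]
with $C_1\geq1$ to be chosen. Note that $\sum_{m\le N}\gamma_m/m$ is bounded. We call stage $m$ \emph{regular} if
\begin{itemize}
\item[(R1)] $\norm{S_{ac}}\le\eps_m$ for all $a,c\in I_m$;
\item[(R2)] $\sum_cP_{ac}^2\le\eps_m^3$ for all $a\in I_m$;
\item[(R3)] $\norm{g_m}_\op\le C_0+1$, and $\Phi_m$ has norm at most $\gamma_m$ on traceless matrices.
\end{itemize}
Let $\cA_m$ be the event that the stages $N,\dots,m$ are all regular, and put $\E_m[\,\cdot\,]=\E[1_{\cA_m}\,\cdot\,]$.

\begin{prop}\label{prop:reg}
There are $C_1,m_*,c>0$ such that $\Pb(\cA_m^c)\lesssim\ue^{-m^c}$ for $m_*\le m\le N$.
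\end{prop}

\begin{proof}
We use Freedman's inequality for matrices \cite{Tro11}. Suppose that martingale differences $\Delta_i$ of dimension at most $q$ have norm at most $R$, and that the sums of the conditional expectations of $\Delta_i\Delta_i^*$ and of $\Delta_i^*\Delta_i$ have norm at most $v$. Then all partial sums have norm less than $t$, except with probability $2q\exp(-t^2/(2v+Rt))$.

We stop the process at the first irregular stage and group the steps into dyadic blocks $M/2<m\le M$. Within a block we write $\eps=\eps_M$ and condition on the stage $M$. Union bounds then involve only the $M$ sites that are still open. In each application below the failure probability is $O(\ue^{-M^c})$ for some $c>0$. It suffices to show that, when no block with $M\geq m$ fails, the three conditions hold at stage $m$.

\emph{Condition} (R1). By \eqref{eq:step} and \eqref{eq:Z}, $S_{ac}$ is a martingale as long as $a$ and $c$ are open. Its increments are $O(\eps^2)$. Their conditional variance is $O(m^{-1}\sum_bP_{ab}P_{bc})=O(\eps^3/m)$, by (R2). So it moves by at most $\eps^{5/4}$ in a block. Summing over blocks gives $\norm{S_{ac}}\le N^{-2\delta}+C\eps_m^{5/4}\le\eps_m$.

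\emph{Condition} (R3). Let $\Phi^{\rm cl}$ be the average of $\Phi'$ over $\theta_b$. By \eqref{eq:Z}, $1-\Phi^{\rm cl}$ is the Schur complement of $1-\Phi$ obtained by eliminating the block $b$. Let $\Pi'$ be the orthogonal projection onto the traceless block diagonal matrices supported on $I'$. Eliminating $Y_b$ from an equation $(1-\Phi)Y=\Pi'Y_0$ shows that the inverse of $1-\Phi^{\rm cl}$ on this space is $\Pi'g\Pi'$.

Put $\xi=\Phi'-\Phi^{\rm cl}$, so that $\xi=\Pi'\xi\Pi'$. For $Y$ supported on $I'$, the block $(\xi Y)_a$ consists of $S_{ab}Z(SYS^*)_{ba}$, a similar term containing $Z^*$, and the centred version of $S_{ab}Z(\Phi Y)_bZ^*S_{ab}^*$. Unitarity of $S$ and (R1) give
\[
\norm{\xi Y}^2\lesssim\eps^2\sum_cP_{bc}\norm{Y_c}^2,
\]
and the same bound holds for $\xi^*$. Hence $\norm\xi_\op\lesssim\eps^2$, while $\E'\xi^*\xi$ and $\E'\xi\xi^*$ have norm $O(\eps^2/m)$. In particular $g'$ exists and is bounded, and the resolvent identity gives
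\[
g'=\Pi'(g+\Delta)\Pi',\qquad \Delta=g\xi g+g\xi g'\xi g .
\]
The increment $\Delta$ has norm $O(\eps^2)$. Its conditional mean and variances have norm $O(\eps^2/m)$; for the mean, use $\E'\xi=0$ and the Cauchy--Schwarz inequality. So the partial sums of the $\Delta$ in a block are $O(M^{-\delta/2})$. The projections $\Pi_m$ are nested, and therefore
\begin{equation}\label{eq:g}
\norm{g_m-\Pi_mg_N\Pi_m}_\op\lesssim m^{-\delta/2}.
\end{equation}
This proves the first half of (R3).

For the second half, note that $g_N-\Pi_N=g_N\Phi_N$. Let $R_b$ be the restriction to the block $b$. The positive operators $g_N\Phi_NR_b\Phi_N^*g_N^*$ have norm $O(N^{-4\delta})$, and their sum is bounded. Except with probability $O(\ue^{-c\sqrt N})$, the set $I_m$ can be coupled to lie inside a Bernoulli set of density $\min(1,2m/N+N^{-1/2})$. Freedman's inequality for the sum over that set gives
\[
\norm{g_N\Phi_N\Pi_m}_\op^2\lesssim m/N+N^{-\delta}
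\]
for all $m$, except with probability $O(\ue^{-N^c})$. Now use \eqref{eq:g} and $\Phi_m\Pi_m=(1-\Phi_m)(g_m-\Pi_m)$. The constants so far do not involve $C_1$, and we choose $C_1$ accordingly.

\emph{Condition} (R2). Put $U_a=\sum_cP_{ac}^2$. Expanding \eqref{eq:step} gives $U_a'\le U_a+\eta_1+\eta_2$, where
\[
\eta_1=4\Re\Tr\Big(S_{ab}Z\sum_{c\ne b}S_{bc}P_{ac}S_{ac}^*\Big),\qquad
\eta_2=C\sum_c\big(P_{ac}P_{ab}P_{bc}+P_{ab}^2P_{bc}^2\big).
\]
The term $\eta_1$ has mean zero. By unitarity, $\sum_b\sup_{\theta_b}\eta_1^2\lesssim\eps^2\sum_cP_{ac}^3\lesssim\eps^7$. Also $\eta_2\lesssim\eps^5$. Since $P/r$ is the compression of $\Phi$ to scalar blocks, (R3) gives
\[
\sum_b\eta_2\lesssim\gamma_mU_a+m^{-1}+\eps^6\lesssim\gamma_mU_a+\eps^4 .
\]
The martingale part of $\eta_1+\eta_2$ therefore moves by at most $\eps^{13/4}$ in a block. Initially $U_a\le rN^{-4\delta}$, so
\[
U_a(m)\lesssim\eps_m^{13/4}+\sum_{l>m}\frac{\gamma_l}lU_a(l).
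\]
Gronwall's inequality gives $U_a(m)\lesssim\eps_m^{13/4}$. This implies (R2) if $m_*$ is large.
\end{proof}

\subsection*{Multilinear forms}

Let $T$ be a deterministic complex multilinear form of order $2p$ on $\C^n$, and let $T_m$ be its composition with $W_{I_m}$ in each argument. Denote by $\Lambda_{st}T_m$ the trace of $T_m$ in the arguments $s,t$ over an orthonormal basis of $\{v:S_mv=\bar v\}$. Equivalently, it is the contraction of these arguments with $S_m^*$.

A \emph{pattern} $\omega$ of size $j$ is a choice of $j$ disjoint pairs of arguments, together with a sign for each of these $2j$ arguments. A pair is \emph{mixed} if its two signs differ. For distinct $a_1,\dots,a_j\in I_m$, let $F_\omega(a_1,\dots,a_j)$ be obtained from $T_m$ by inserting $\iota_{a_i}^\pm$, with the given signs, into the $i$th pair. The other arguments are called free. We set $F_\omega=0$ if two indices coincide, and put
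\[
y_\omega=\sum_{a_1,\dots,a_j}\norm{F_\omega(a_1,\dots,a_j)}^2 .
\]
Since $\sum_a\iota_a^\pm\iota_a^{\pm*}=1$, we have $y_\omega\le\norm{T_m}^2$, with equality for the empty pattern.

\begin{lem}\label{lem:step}
If stage $m$ is regular and $\omega$ has size $j$, then
\begin{equation}\label{eq:onestep}
m(\E'y_\omega'-y_\omega)\le-jy_\omega+2\sum_{i\ \mathrm{mixed}}\beta_i+C\sum_{\abs{\omega'}=j+1}y_{\omega'}+C\eps_m\norm{T_m}^2,
\end{equation}
where the numbers $\beta_i$ satisfy both
\begin{equation}\label{eq:beta}
\beta_i\le y_\omega\qquad\text{and}\qquad
\beta_i\le\gamma_my_\omega+\frac Cm\Big(\norm{T_m}^2+\sum_{s<t}\norm{\Lambda_{st}T_m}^2\Big).
\end{equation}
\end{lem}

\begin{proof}
Write $T,F,\eps$ for $T_m,F_\omega,\eps_m$. By \eqref{eq:step} and the one-step version of \eqref{eq:TR},
\[
W\iota_a'^+=\iota_a^++\iota_b^+ZS_{ba},\qquad W\iota_a'^-=\iota_a^-+\iota_b^-\overline{ZS_{ba}}.
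\]
Let $\tilde F$ be the restriction of $F$ to indices different from $b$. Then $F'$ is obtained by composing $\tilde F+\rho$ with $W$ in the free arguments. Here $\rho$ is a sum of boundedly many terms, in each of which at least one paired argument has been moved from $a_i$ to $b$.

For such a term let $O_1$ and $O_2$ be the sets of pairs in which one, respectively both, arguments have moved. Its norm at $a=(a_1,\dots,a_j)$ is at most
\begin{equation}\label{eq:rho}
C\prod_{i\in O_1}P_{ba_i}^{1/2}\prod_{i\in O_2}P_{ba_i}\;\cdot\,t\big(b,(a_i)_{i\notin O_2}\big),
\qquad\text{where}\quad\sum t^2\le\norm T^2 .
\end{equation}
The last bound holds because each index of $t$ is inserted into at least one argument of $T$. It follows that $\sum_b\sup_{\theta_b}\norm\rho^2\lesssim\eps^2\norm T^2$.

Now expand $WW^*=1+X$ in each free argument and average over $\theta_b$. We consider the resulting terms of $\norm{F'}^2$ and sum them over $b$.

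The term $\norm{\tilde F}^2$ sums to $(m-j)y_\omega$. In the other terms that are quadratic in $\tilde F$, a single factor $X$ averages to zero. Two or more factors are bounded using $X=E_bXE_b$ in two of the free arguments. As $b$ differs from all $a_i$, this contributes at most $C\sum_{\abs{\omega'}=j+1}y_{\omega'}$.

The terms quadratic in $\rho$ contribute $O(\eps^2\norm T^2)$. A cross term containing $X$ is at most $C\norm{E_b\tilde F}\norm\rho$, with $E_b$ acting in one free argument. These contribute $O(\eps\norm T^2)$, because $\sum_bE_b$ is bounded.

There remains $2\Re\sum_b\la\tilde F,\E\rho\ra$. If a term of $\rho$ involves at least two pairs, then \eqref{eq:rho} and Cauchy--Schwarz bound its contribution by
\[
C\Big(\sum_{a,b}\norm{F(a)}^2\prod_{i\in O_1\cup O_2}P_{ba_i}\Big)^{1/2}\Big(\sum_{a,b}t^2\prod_{i\in O_2}P_{ba_i}\Big)^{1/2}\lesssim\eps\norm T^2 .
\]
If it involves only the pair $i$, then by \eqref{eq:Z} it has mean zero unless the pair is mixed and both of its arguments have moved. In that case regard $F$ as an $r\times r$ matrix in this pair, with the positive argument as row index. We have $\E\,Z\otimes\bar Z=1+O(\eps^2)$ and $S_{ba}^T=S_{ab}$. So, up to $O(\eps^2\norm T^2)$, the contribution is $2\beta_i$ with
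\[
\beta_i=\Re\la F,\Phi^{(i)}F\ra,
\]
where $\Phi^{(i)}$ is $\Phi$ acting on this matrix and on the index $a_i$.

The first bound in \eqref{eq:beta} holds because $\Phi$ is a contraction. For the second, apply (R3) to the traceless part. The component along the identity has squared norm $(rm)^{-1}\norm{\sum_{a_i}\Tr F}^2$. The sum here is a restriction of $\Lambda_{st}T$, apart from the omitted terms in which $a_i$ equals another index. Those have total norm $O(\norm T)$.
\end{proof}

Put $Y_j(m)=\E_m\sum_{\abs\omega=j}y_\omega$ and $\Theta(m)=\E_m\sum_{s<t}\norm{\Lambda_{st}T_m}^2$. Thus $Y_0(m)=\E_m\norm{T_m}^2$.

\begin{prop}\label{prop:tensor}
For $m_*\le m\le M\le N$,
\begin{align}
Y_0(m)&\lesssim(M/m)^p\,Y_0(M),\label{eq:T1}\\
Y_0(m)&\lesssim\norm T^2+\sum_{l>m}\Theta(l)/l^2,\label{eq:T2}\\
Y_1(m)&\lesssim(m/N)^{1/2}\norm T^2+\sum_{l>m}\frac1l\Big(\frac ml\Big)^{1/2}\Big(\eps_lY_0(l)+\frac{\Theta(l)}l\Big).\label{eq:T3}
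\end{align}
\end{prop}

\begin{proof}
Since $\cA_{m-1}\subset\cA_m$, we may take expectations in \eqref{eq:onestep}. The first bound in \eqref{eq:beta} gives
\[
m\big(Y_j(m-1)-Y_j(m)\big)\le jY_j(m)+CY_{j+1}(m)+C\eps_mY_0(m),\qquad Y_{p+1}=0 .
\]
Let $\mu=\max_{m\le l\le M}(l/M)^pY_0(l)$. Solving these inequalities in the order $j=p,\dots,0$ gives
\[
(l/M)^pY_j(l)\lesssim Y_0(M)+\eps_m\mu\qquad(m\le l\le M).
\]
For $j=0$ the last term can be absorbed once $m$ exceeds a constant. Each of the boundedly many remaining steps costs a bounded factor, as $W$ is bounded. This proves \eqref{eq:T1}.

Next let $Y=\sum_{j\ge1}K^jY_j$, with $K$ a large constant. The second bound in \eqref{eq:beta} gives
\[
m\big(Y(m-1)-Y(m)\big)\le-(\tfrac12-C\gamma_m)Y(m)+C\eps_mY_0(m)+C\Theta(m)/m .
\]
Since $\sum\gamma_m/m$ is bounded, this implies \eqref{eq:T3}. Insert \eqref{eq:T3} into $m(Y_0(m-1)-Y_0(m))\lesssim Y_1(m)+\eps_mY_0(m)$ and sum over $m$. Gronwall's inequality then gives \eqref{eq:T2}.
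\end{proof}

We first apply this to quadratic forms. If $A\in\cD^0$ is real and symmetric, define
\begin{equation}\label{eq:gauge}
Y=g^*A,\qquad Q^A=A-Y+S^*YS,\qquad n\sigma^2(A)=\la A,(2g-1)A\ra .
\end{equation}
Then $Q^A=S^*YS-\Phi^*Y$ has vanishing diagonal blocks. Hence
\[
\norm{Q^A}^2=\norm Y^2-\norm{Y-A}^2=n\sigma^2(A).
\]
Also $c_j^*Q^Ac_j=c_j^*Ac_j$ for every level, because $Sc_j$ and $c_j$ differ by a phase in each block.

\begin{cor}\label{cor:quad}
Let $m\ge m_*$ and $p\geq 1$.
\begin{itemize}
\item[(a)] If $Q$ is Hermitian and traceless with $\norm Q^2\lesssim n$, then $\E_m\big(\norm{Q_m}^{2p}+\abs{\Tr Q_m}^{2p}\big)\lesssim n^p$.
\item[(b)] $\E_m\norm{H_m}^{2p}\lesssim n^{2p}m^{-p}$ and $\E_m\abs{\Tr H_m-n}^2\lesssim n^2/m$.
\item[(c)] If $Q=Q^A$ with $\norm A^2\lesssim n$, then $\E_m\abs{\Tr Q_m}^2\lesssim n\eps_m$ and
\[
\E_m\norm{Q_m}^2=n\sigma^2(A)+O(nm^{-\delta/2}).
\]
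\end{itemize}
\end{cor}

\begin{proof}
By \eqref{eq:TR}, the bilinear form $q(v,w)=v^TSQw$ restricts to $v^TS_mQ_mw$. Its trace is $\tau_m=\Tr Q_m$. The four patterns of size one give the diagonal blocks of $Q_m$, $S_mQ_m$, $Q_mS_m^*$ and $S_mQ_mS_m^*$. Let $h_b$ be the total norm of these blocks at $b$, and put $h^2=\sum_bh_b^2$. The increment $\tau'-\tau=\Tr QX$ has mean zero and is $O(h_b)$.

(a) Take $T=q^{\otimes p}$, and let $\mu$ be the maximum over $l\ge m$ of $n^{-p}\E_l(\norm{Q_l}^{2p}+\abs{\tau_l}^{2p})$. Then $\Theta(l)\lesssim n^p\mu$. By \eqref{eq:T2} and \eqref{eq:T3},
\[
n^{-p}Y_0(l)\lesssim1+\mu/l,\qquad
n^{-p}\E_lh^{2p}\lesssim n^{-p}Y_1(l)\lesssim(l/N)^{1/2}+\eps_l\mu .
\]
Taylor's formula gives $\E'\abs{\tau'}^{2p}\le\abs\tau^{2p}+Cl^{-1}(\abs\tau^{2p-2}h^2+h^{2p})$ at stage $l$. We apply H\"older's inequality and sum over $l$, using $\tau_N=0$. The result is
\[
\mu\lesssim1+\mu^{1-1/p}+m^{-\delta/p}\mu .
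\]
So $\mu\lesssim1$ once $m$ exceeds a constant, and the remaining steps again cost a bounded factor.

(b) Take $Q=1$. The first bound is \eqref{eq:T1} for $q^{\otimes p}$. For the second, sum the variances of the increments of $\tau$, which are $O(\E_l\norm{H_l}^2/l)=O(n^2/l^2)$.

(c) Let $y_1$ and $y_2$ be the squared norms of the block diagonal parts of $Q_m$ and $S_mQ_m$. Initially $y_1=0$. Also $y_2\lesssim N^{-4\delta}n$ initially, since $SQ^A=YS-S\,\Phi^*Y$. Lemma \ref{lem:step} with $p=j=1$, together with (a), gives
\[
m\big(\E_{m-1}y_i-\E_my_i\big)\le(-1+2\gamma_m)\E_my_i+C\eps_mn .
\]
Hence $\E_my_i\lesssim\eps_mn$.

The last term of \eqref{eq:X} is $O(\eps_m)$. So $\abs{\Tr QX}\lesssim\norm{(SQ)_{bb}}+\eps_mh_b$, and summing variances gives the bound for $\tau_m$. Furthermore,
\[
\E'\norm{Q'}^2-\norm Q^2=\E'\Tr(QXQX).
\]
The terms containing $Zs$ twice, or $s^*Z^*$ twice, have mean zero. The others are $O(\norm{Q_{bb}}h_b+\eps_mh_b^2)$. The difference is therefore $O\big(m^{-1}(y_1^{1/2}\norm Q+\eps_m\norm Q^2)\big)$, whose expectation is $O(nm^{-1-\delta/2})$. We sum this over the steps. The contribution lost on leaving $\cA_m$ is negligible, by (a), Proposition \ref{prop:reg} and Cauchy--Schwarz.
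\end{proof}

The second application concerns the amplitudes on the closed sites. For $x\notin I$ let
\[
u_x=\ue^{-\ui\theta_x/2}\big(W_IS_I^{-1/2}\big)_x .
\]
This is a real $r\times d$ matrix, which evaluates real waves at $x$. The matrix $\Sigma=n^{-1}S_I^{1/2}H_IS_I^{-1/2}$ is real and positive.

\begin{cor}\label{cor:gauss}
Let $I=I_\ell$ with $\ell=\lfloor\ln N\rfloor$. For each $p$ there is $c_p>0$ such that the following holds with probability $1-o(1)$. When $x$ is chosen uniformly outside $I$, the joint moments of order $2p$ of the entries of $u_x$ differ by at most $N^{-c_p}$ from those of a matrix with independent $\mathcal N(0,\Sigma)$ rows.
\end{cor}

\begin{proof}
For $\mathbf i\in\{1,\dots,r\}^{2p}$ define the deterministic forms
\begin{align*}
M_{\mathbf i}(c^1,\dots,c^{2p})&=\sum_x\prod_{s\ \rm odd}c^s_{x,i_s}\prod_{s\ \rm even}(Sc^s)_{x,i_s},\\
G_{\mathbf i}(c^1,\dots,c^{2p})&=N\sum_{\rm pairings}\ \prod_{\{s,t\}}\delta_{i_si_t}\,\frac{(c^s)^TSc^t}n .
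\end{align*}
In an orthonormal basis of real waves, a closed site $x$ contributes to $M_{\mathbf i}$ the tensor product of the rows $u_{x,i_s}$. An open site contributes a tensor of norm one. The form $G_{\mathbf i}$ restricts to $N$ times the Gaussian moment tensor. By Corollary \ref{cor:quad}(b), its squared norm has $\E_m$-expectation $O(N^2m^{-p})$.

Put $T=M_{\mathbf i}-G_{\mathbf i}$, so that $\norm T^2\lesssim N$. We claim that for every fixed $\alpha>0$,
\begin{equation}\label{eq:ind}
\E_m\norm{T_m}^2\lesssim N+N^2m^{-p-2\delta}\qquad(m\ge N^\alpha),
\end{equation}
with a constant that may depend on $\alpha$. We use induction on $p$. For $p=0$ we have $T=0$.

Apply \eqref{eq:step} to the closing of $x$ in the system with open set $I_m\cup\{x\}$. If that system satisfies (R1), we find
\begin{equation}\label{eq:shell}
u_xu_x^T=Zss^*Z^*=1+O(\eps_m).
\end{equation}
By Proposition \ref{prop:reg} and a union bound, \eqref{eq:shell} holds for all closed $x$, except with probability $O(N\ue^{-m^c})$. The exceptional event is negligible, since \eqref{eq:T1} applied to $T\otimes T$ bounds fourth moments by a power of $N$. Outside it we also have $\Tr H_m=n(1+O(\eps_m))$.

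Let $\mathbf i'$ be $\mathbf i$ with the entries $s,t$ deleted. By \eqref{eq:shell}, $\Lambda_{st}M_{\mathbf i}$ equals $\delta_{i_si_t}M_{\mathbf i'}$ up to two errors. The open sites give an error of norm $O(m)$. The closed sites give an error of squared norm at most
\[
C\eps_m^2\sum_{i=1}^r\sum_{x,x'\notin I_m}(u_{x,i}\cdot u_{x',i})^{2p-2}.
\]
For each $i$, the inner sum is the squared norm of the closed part of $M_{(i,\dots,i)}$, a form of order $2p-2$. By induction its expectation is $O(N+m^2+N^2m^{1-p})$. Similarly,
\[
\Lambda_{st}G_{\mathbf i}=\delta_{i_si_t}\frac{\Tr H_m}nG_{\mathbf i'}+O\big(N(\norm{H_m}/n)^p\big).
\]
Subtracting, and using the inductive hypothesis, we get
\[
\Theta(m)\lesssim N+m^2+N^2m^{1-p-2\delta}.
\]
Now \eqref{eq:T2} proves \eqref{eq:ind}.

Use \eqref{eq:ind} at $M=\lceil N^{1/2p}\rceil$, and then \eqref{eq:T1} from $M$ down to $\ell$. This gives $\E_\ell\norm{T_\ell}^2\lesssim N^2M^{-2\delta}$. The corollary follows from Markov's inequality, since the $\ell$ open sites are negligible.
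\end{proof}

We can now identify the last stages of the process.

\begin{prop}\label{prop:inv}
Fix $m\ge m_*$, and let $I=I_m$ and $d=rm$. Let $Q=Q^A$ with $\norm A^2\lesssim n$. As $N\to\infty$, the triples $(\hat S,\hat L/n,\hat Q/\sqrt n)$ are tight. Every limit in law has the form
\[
(V^TV,\ V^*\mathsf LV,\ V^*\mathsf QV),
\]
where $\mathsf L,\mathsf Q$ are random real symmetric matrices and $V$ is an independent Haar distributed element of $U(d)$.
\end{prop}

\begin{proof}
Write $L=1+(L-1)$ and apply Corollary \ref{cor:quad} at a fixed large stage $m'$. Then use \eqref{eq:WW} for the steps from $m'$ to $m$. Since $\Pb(\cA_{m'}^c)$ is arbitrarily small, this proves tightness. Averaging over a common shift of the open phases shows that $(1-\hat S)^{-1}$ is tight as well.

Next, $Q-S^*\bar QS=Y'-S^*Y'S$ with $Y'=A-Y-\bar Y\in\cD$. We have $\E\norm{Y'|_I}^2\lesssim m$. So \eqref{eq:TR} and \eqref{eq:cob} show that in the limit $\hat Q/\sqrt n$ is a real form on real waves. The same applies to $\hat L/n$.

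It therefore suffices to prove that every limit law is invariant under
\begin{equation}\label{eq:action}
(\hat S,\hat L,\hat Q)\mapsto(V^T\hat SV,\,V^*\hat LV,\,V^*\hat QV),\qquad V\in U(d).
\end{equation}
Indeed, one can then average over $V$ and absorb $\hat S^{1/2}$ into $V$. Invariance under diagonal $V$ with scalar blocks holds exactly, because the open phases are uniform and independent of $S_I,L_I,Q_I$. These matrices together with $O(d)$ generate $U(d)$, since the orthogonal conjugates of a nontrivial projection span all real symmetric matrices. It remains to treat $V\in O(d)$.

Let $J$ be a second uniformly random set of $\ell=\lfloor\ln N\rfloor$ sites. Up to an event of probability $o(1)$, we may take the sites of $I$ to be independent and uniform outside $J$. Write $\tilde S=S_{I\cup J}$, and set
\[
Z=(D|_I^{-1}-\tilde S_{II})^{-1},\qquad w=Z\tilde S_{IJ},\qquad \Xi=(D|_J^{-1}-S_J)^{-1}.
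\]
By Proposition \ref{prop:reg}, $Z=D|_I+o(1)$ in probability. Let $u$ be the real matrix whose block rows are the $u_x$, $x\in I$, of the system with open set $J$. Then $w=D|_I^{1/2}uS_J^{1/2}$.

Let $c=W_Iv$, $y=c|_J$ and $\nu=(D|_I^{-1}-S_I)v$. The equations on $I$ and on $J$ read
\begin{equation}\label{eq:split}
v=Z\nu+wy,\qquad y=\Xi w^T\nu .
\end{equation}
Consequently
\begin{equation}\label{eq:R0}
(1-\hat S)^{-1}=1+uR_0u^T+o(1),\qquad R_0=S_J^{1/2}\Xi S_J^{1/2}.
\end{equation}
By \eqref{eq:split} we also have $c=W_Jy+c'$ with $c'=W_{I\cup J}(Z\nu,0)$. Hence
\[
c^*Qc-y^*Q_Jy=2\Re c'^*Qc-c'^*Qc' .
\]
Let $\mathsf R$ consist of the rows of $Q_{I\cup J}$ indexed by $I$, and let $\tilde W$ be the extension map from $I$ to $I\cup J$. The right hand side is $O\big(\abs v^2(\norm{\mathsf R}+\norm{\mathsf R\tilde W})\big)$. Condition on the set $I\cup J$ and the phases outside it. Then $I$ is a uniform subset, so by \eqref{eq:WW} both $\norm{\mathsf R}^2$ and $\norm{\mathsf R\tilde W}^2$ have conditional mean at most $(m/\ell)\norm{Q_{I\cup J}}^2$. By Corollary \ref{cor:quad} the error is $o(\sqrt n)$ in probability. The same argument for $L$ gives an error $o(n)$. Thus
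\begin{equation}\label{eq:R12}
\begin{aligned}
(1-\hat S^*)^{-1}(\hat L/n)(1-\hat S)^{-1}&=uR_1u^T+o(1),\\
(1-\hat S^*)^{-1}(\hat Q/\sqrt n)(1-\hat S)^{-1}&=uR_2u^T+o(1),
\end{aligned}
\end{equation}
where $R_1$ and $R_2$ are $(\Xi S_J^{1/2})^*(\,\cdot\,)\,\Xi S_J^{1/2}$ applied to $L_J/n$ and $Q_J/\sqrt n$.

The matrices $R_i$ depend only on $(D,J)$, and not on $I$. A common shift of the phases on $J$ shows that $\norm\Xi_\op\le\ell^2$ with probability $1-o(1)$. So $\norm{R_i}\le\ell^C$ with probability $1-o(1)$.

Now condition on $(D,J)$. The block rows of $u$ are independent and identically distributed. They are symmetric in law, because of the signs in $D^{1/2}$. Let $\tilde u$ have $d$ independent $\mathcal N(0,\Sigma)$ rows, and put
\[
\mathcal Y=(uR_iu^T)_{i=0,1,2},\qquad\tilde{\mathcal Y}=(\tilde uR_i\tilde u^T)_{i=0,1,2}.
\]
By Corollary \ref{cor:gauss}, any fixed conditional moment of $\mathcal Y$ differs from that of $\tilde{\mathcal Y}$ by $O(\ell^CN^{-c})=o(1)$, with probability $1-o(1)$.

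Let $\varsigma^2$ be the conditional second moment of $\norm{\tilde{\mathcal Y}}$. As $\tilde{\mathcal Y}$ is quadratic in Gaussian variables, its $L^p$-norms are at most $Cp\,\varsigma$. The Paley--Zygmund inequality then shows that, if $\varsigma\ge1$, we have $\norm{\mathcal Y}\ge\varsigma/2$ with conditional probability bounded below. But $\mathcal Y$ is tight, by \eqref{eq:R0} and \eqref{eq:R12}. Hence $\varsigma$ is tight.

For bounded $\varsigma$ the conditional laws of $\tilde{\mathcal Y}$ have uniform exponential tails, so their limits are determined by their moments. It follows that $\mathcal Y$ and $\tilde{\mathcal Y}$ have the same limits in law. The law of $\tilde{\mathcal Y}$ is invariant under conjugation by $O(d)$. By \eqref{eq:R0} and \eqref{eq:R12}, this proves \eqref{eq:action} for $V\in O(d)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:rate} and \ref{thm:BGS}}\label{sec:proofs}

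We first prove the results for the matrix model. For a Hermitian matrix $A$ put
\[
A_j=c_j^*Ac_j/c_j^*Lc_j .
\]

\begin{prop}\label{prop:main}
Assume \eqref{eq:H}, and let $A$ be Hermitian and traceless with $\norm A^2\lesssim n$. The following hold uniformly in $S$, $L$, $A$ and the choice of the $c_j$.
\begin{itemize}
\item[(a)] $\avg{\abs{A_j}^p}\lesssim n^{-p/2}$ for every integer $p\ge1$.
\item[(b)] If $A$ is real and block diagonal, then $n\avg{A_j^2}=2\sigma^2(A)+o(1)$ as $N\to\infty$.
\item[(c)] The point process $\{n\kappa_j/2\pi\}$ converges in law to $\mathrm{Sine}_1$ as $N\to\infty$.
\end{itemize}
\end{prop}

\begin{proof}
(a) The vector $c_j$ does not depend on the order of the sites. So, for fixed phases, $\abs{c_j|_{I_m}}^2/m$ is a nonnegative martingale in decreasing $m$, starting at $1/N$. With probability at least $1/2$ over the order,
\begin{equation}\label{eq:sample}
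\abs{c_j|_{I_m}}^2\le2m/N\qquad\text{for all }m .
\end{equation}
Run the closing process with the phases $\theta+\kappa_jL$. Let $\bar m$ be its first irregular stage, or $m_*$ if there is none. At that stage the level is visible. Writing $Q=A$, we get from \eqref{eq:sample}
\[
\abs{A_j}^p\lesssim\norm{Q_{\bar m}}^p\,\abs{c_j|_{I_{\bar m}}}^{2p}
\lesssim\norm{Q_{\bar m}}^p\Big(\frac{\bar m}N\Big)^{p-1}\frac{\abs{c_j|_{I_{\bar m}}}^2}{c_j^*Lc_j}.
\]
Both $Q_m$ and the event $\bar m=m$ depend only on the order and on the phases outside $I_m$. We average over the order and apply \eqref{eq:count1} for each $m$:
\[
\avg{\abs{A_j}^p}\lesssim\sum_{m\ge m_*}(m/N)^p\,\E\big[\norm{Q_m}^p;\bar m=m\big].
\]
On the event $\bar m=m$, the event $\cA_{m+1}$ holds and $\norm{Q_m}\lesssim\norm{Q_{m+1}}$. By Corollary \ref{cor:quad}(a), Proposition \ref{prop:reg} and Cauchy--Schwarz, the expectation is $O(n^{p/2}\ue^{-m^c/2})$. This proves (a).

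\medskip
For (b) and (c) it suffices to consider a sequence of models with $N\to\infty$. Passing to a subsequence, we may assume that $\sigma^2(A)\to\sigma^2$ and that the triples in Proposition \ref{prop:inv} converge for every $m$. We let first $N\to\infty$ and then $m\to\infty$.

In the limit $N\to\infty$, the matrix $\hat S=V^TV$ belongs to the circular orthogonal ensemble, and its spectrum is almost surely simple. If $o$ is a real eigenvector with eigenphase $\vartheta$, then $z=\ue^{-\ui\vartheta/2}Vo$ is real. Multiplying $V$ on the left by an orthogonal matrix leaves $\hat S$ unchanged. So we may take $z$ to be uniform on the unit sphere of $\R^d$ and independent of $(\mathsf L,\mathsf Q)$. Therefore
\[
\Big(\lambda,\ \frac d{\sqrt n}\,o^*\hat Qo\Big)\longrightarrow\big(d\,z^T\mathsf Lz,\ \chi\big)\quad\text{in law},\qquad \chi=d\,z^T\mathsf Qz .
\]
Given $\mathsf L$, the first component has mean $\Tr\mathsf L$ and variance at most $2\norm{\mathsf L}^2$. By Corollary \ref{cor:quad}(a),(b), it tends to $1$ in probability as $m\to\infty$. Since $\lambda\ge0$ and $\E\lambda\le1$, we conclude that
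\begin{equation}\label{eq:lambda}
\lim_{m\to\infty}\limsup_{N\to\infty}\E\abs{\lambda-1}=0 .
\end{equation}
Taking $G=1$ in \eqref{eq:count2}, we see that the levels that are invisible or multiple have total weight tending to zero in this double limit.

(b) Put $\zeta=2\norm{\mathsf Q}^2+(\Tr\mathsf Q)^2$. Integration over the sphere gives
\[
\E[\chi^2\mid\mathsf Q]=\frac d{d+2}\,\zeta,\qquad\E[\chi^4\mid\mathsf Q]\lesssim\zeta^2 .
\]
By Corollary \ref{cor:quad} and Proposition \ref{prop:reg}, the law of $\zeta$ is a sum of two parts. One has mass $O(\ue^{-m^c})$. The other has bounded second moment and first moment $2\sigma^2+O(m^{-\delta/2})$. Hence, for $G_R(t)=\min(t^2,R^2)$,
\[
\limsup_{m\to\infty}\big\lvert\E G_R(\chi)-2\sigma^2\big\rvert\lesssim R^{-2}.
\]
We have $A_j=c_j^*Q^Ac_j/c_j^*Lc_j$. So \eqref{eq:count2} and \eqref{eq:lambda} show that $\avg{G_R(\sqrt nA_j)}-\E G_R(\chi)$ tends to zero in the double limit. By (a) with $p=4$, removing the truncation changes the first term by $O(R^{-2})$. Letting $R\to\infty$ proves (b).

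(c) Rescale the branches in Lemma \ref{lem:count} by $x=n\kappa/2\pi$ and $\phi_i=d\vartheta_i/2\pi$. The visible levels are the solutions of $\phi_i(x)\in d\Z$. By \eqref{eq:HF}, $\phi_i'$ is the value of $\lambda$ on the $i$th eigenvector. Fix $R>1$, let $d>6R$, and put
\[
\Delta=\int_{-R}^R\sum_i1\big[\operatorname{dist}(\phi_i(x),d\Z)\le3R\big]\,\abs{\phi_i'(x)-1}\,\ud x .
\]
The law of the phases is invariant under translation in $x$ and under a common shift of the open phases. So $\E\Delta=12R^2\,\E\abs{\lambda-1}$, which tends to zero in the double limit.

Suppose $\Delta<1$. Consider a lift of a branch which vanishes somewhere in $[-R,R]$, or which is at most $R$ in modulus at $x=0$. It stays within $3R$ of zero on $[-R,R]$, and so differs there from $\phi_i(0)+x$ by at most $\Delta$. Hence the visible levels in $[-R+1,R-1]$ are the points $-\phi_i(0)$, up to errors $\Delta$. The expected number of invisible levels in this window tends to zero.

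As $N\to\infty$, the $\phi_i(0)$ converge in law to the rescaled eigenphases of the circular orthogonal ensemble of size $d$. As $d\to\infty$, these converge to $\mathrm{Sine}_1$; see \cite{For10}. That process is symmetric under reflection, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
We may assume that $B$ is large. Take the edges as sites, so that $N=B$, $r=2$ and $n=T_H$. On each edge an eigenfunction with eigenvalue $k^2>0$ is a sum of two plane waves. Let $\tilde c_b$ be the amplitude of the wave on the directed edge $b$ when it reaches its terminal vertex. The vertex conditions are equivalent to
\[
\tilde c=\ue^{\ui kL}\mathsf J\tilde\Sigma\,\tilde c,\qquad\tilde\Sigma=\bigoplus_v\sigma^{(v)},
\]
where $\mathsf J$ reverses the directed edges. Let $\mathsf J^{1/2}$ be a symmetric, unitary, block diagonal square root. Then $c=\mathsf J^{-1/2}\tilde c$ satisfies $c=\ue^{\ui kL}Sc$, and $S=\mathsf J^{1/2}\tilde\Sigma\mathsf J^{1/2}$ is symmetric and unitary.

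By (A1), the first condition in \eqref{eq:H} holds with $\delta=\min(\delta_0/3,1/4)$. Conjugation by $\mathsf J^{1/2}$ identifies $\Phi$ with the corresponding operator for $\mathsf J\tilde\Sigma$. As the graph is simple, that operator preserves the splitting of $\cD$ into diagonal and off-diagonal matrices. On the diagonal matrices it is $\mathsf M$. It sends an off-diagonal matrix unit of an edge to the other one, multiplied by the two reflection amplitudes of that edge. So its norm on off-diagonal matrices is at most $B^{-2\delta_0}$. By (A2), the second condition in \eqref{eq:H} holds with $\max(C_0,2)$ in place of $C_0$.

Let $A$ have scalar blocks $L_e(f_e-\bar f)$. It is traceless with $\norm A^2\lesssim n$, and $\sigma^2(A)=V(f)$ by \eqref{eq:GK}. Integrating the two plane waves over each edge gives
\[
\la\psi_j,f\psi_j\ra-\bar f=c^*Ac/c^*Lc+O(1/k_j),
\]
where the implied constant depends on the graph.

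It remains to pass from averages over $k$ to averages over $D$. Let $G$ be $\abs{c^*Ac/c^*Lc}^p$, and let $\varphi\ge0$ be continuous with compact support and integral one. Define
\[
G^\pm(D)=\sum_j\varphi(\kappa_j)\,G_j^\pm,
\]
where $G_j^+$ and $G_j^-$ are the maximum and minimum of $G$ on the unit sphere of the kernel at $\kappa_j$. The levels, counted with multiplicity, depend continuously on $D$. So $G^+$ is upper and $G^-$ lower semicontinuous, and both are bounded. Up to an error $o(K)$, the sum $\sum_{k_j\le K}\abs{\la\psi_j,f\psi_j\ra-\bar f}^p$ lies between the two integrals $\int_0^KG^\pm(\ue^{\ui kL})\,\ud k$.

By (A3) and Weyl's theorem, $\ue^{\ui kL}$ equidistributes on the torus of phases. Also $\#\{k_j\le K\}\sim nK/2\pi$. Hence all limit points of the spectral average lie between $\avg{G_j^-}$ and $\avg{G_j^+}$. Proposition \ref{prop:main} applies to both of these, because the choice of the $c_j$ was arbitrary. Its parts (b) and (a) give \eqref{eq:main} and \eqref{eq:moments}.
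\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BGS}]
Away from the bottom of the spectrum, the numbers $k_j-k$ are the levels for $D=\ue^{\ui kL}$. The levels depend continuously on $D$, and $D$ equidistributes as $K\to\infty$. So the limit as $K\to\infty$ exists and is the process $\{n\kappa_j/2\pi\}$ of the matrix model. Now apply Proposition \ref{prop:main}(c).
\end{proof}

\section{Quantum maps}\label{sec:maps}

Proposition \ref{prop:main} with $r=1$ and $L=1$ is a statement about quantised maps on the torus $T^2$. For even $N$, let $S_N$ be the quantised shear, with matrix elements
\[
(S_N)_{qq'}=N^{-1/2}\ue^{\ui\pi(q-q')^2/N},\qquad q,q'\in\Z/N\Z .
\]
Let $U_N=DS_N$, where the kick $D$ multiplies by independent uniform phases in the position basis. The classical counterpart is here a Markov process in which the momentum is randomised at each step. For real $a\in C^\infty(T^2)$, let $\Op_N[a]$ be the Weyl quantisation, and put $\bar a=\int_{T^2}a$.

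\begin{thm}\label{thm:maps}
For all $\epsilon,K>0$, with probability $1-O_{a,\epsilon,K}(N^{-K})$ every normalised eigenfunction $\psi$ of $U_N$ satisfies
\[
\abs{\la\psi,\Op_N[a]\psi\ra-\bar a}\le N^{-1/2+\epsilon}.
\]
If $a$ depends only on the position, then for any measurably chosen orthonormal eigenbasis $\psi_j$,
\[
\E\,\frac1N\sum_{j=1}^N\abs{\la\psi_j,\Op_N[a]\psi_j\ra-\bar a}^2=\frac2N\int_{T^2}(a-\bar a)^2+o\Big(\frac1N\Big).
\]
The eigenphases of $U_N$, multiplied by $N/2\pi$, converge in law to $\mathrm{Sine}_1$.
\end{thm}

\begin{proof}
The matrix $S_N$ is symmetric and unitary, with entries of modulus $N^{-1/2}$. Thus $\Phi$ vanishes on $\cD^0$, and \eqref{eq:H} holds with $\delta=1/4$ and $C_0=1$. The levels are the negatives of the eigenphases, repeated with period $2\pi$. So $\avg\cdot$ is the expected average over the $N$ eigenvalues.

Let $A$ be the traceless part of $\Op_N[a]$. We have $N^{-1}\Tr\Op_N[a]=\bar a+O(N^{-\infty})$ and $\norm A^2=O_a(N)$. Choose each $c_j$ to maximise $\abs{A_j}$ in its eigenspace. The first claim then follows from Proposition \ref{prop:main}(a) with large $p$ and Markov's inequality. If $a$ depends only on the position, then $A$ is real and diagonal, and $\sigma^2(A)=\norm A^2/N\to\int_{T^2}(a-\bar a)^2$. The other two claims are Proposition \ref{prop:main}(b) and (c).
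\end{proof}

{\footnotesize
\begin{thebibliography}{AISW21}

\bibitem[AISW21]{AISW21} N.~Anantharaman, M.~Ingremeau, M.~Sabri and B.~Winn, \emph{Quantum ergodicity for expanding quantum graphs in the regime of spectral delocalization}, J. Math. Pures Appl. \textbf{151} (2021), 28--98.

\bibitem[BG00]{BG00} F.~Barra and P.~Gaspard, \emph{On the level spacing distribution in quantum graphs}, J. Stat. Phys. \textbf{101} (2000), 283--319.

\bibitem[BKS07]{BKS07} G.~Berkolaiko, J.~P. Keating and U.~Smilansky, \emph{Quantum ergodicity for graphs related to interval maps}, Comm. Math. Phys. \textbf{273} (2007), 137--159.

\bibitem[BKW04]{BKW04} G.~Berkolaiko, J.~P. Keating and B.~Winn, \emph{No quantum ergodicity for star graphs}, Comm. Math. Phys. \textbf{250} (2004), 259--285.

\bibitem[BeW10]{BW10} G.~Berkolaiko and B.~Winn, \emph{Relationship between scattering matrix and spectrum of quantum graphs}, Trans. Amer. Math. Soc. \textbf{362} (2010), 6261--6277.

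\bibitem[BGS84]{BGS84} O.~Bohigas, M.-J. Giannoni and C.~Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. \textbf{52} (1984), 1--4.

\bibitem[BrW16]{BW16} M.~Brammall and B.~Winn, \emph{Quantum ergodicity for quantum graphs without back-scattering}, Ann. Henri Poincar\'e \textbf{17} (2016), 1353--1382.

\bibitem[BFB97]{BFB97} P.~W. Brouwer, K.~M. Frahm and C.~W.~J. Beenakker, \emph{Quantum mechanical time-delay matrix in chaotic scattering}, Phys. Rev. Lett. \textbf{78} (1997), 4737--4740.

\bibitem[CES21]{CES21} G.~Cipolloni, L.~Erd\H os and D.~Schr\"oder, \emph{Eigenstate thermalization hypothesis for Wigner matrices}, Comm. Math. Phys. \textbf{388} (2021), 1005--1048.

\bibitem[CdV85]{Col85} Y.~Colin de Verdi\`ere, \emph{Ergodicit\'e et fonctions propres du laplacien}, Comm. Math. Phys. \textbf{102} (1985), 497--502.

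\bibitem[EFK95]{EFK95} B.~Eckhardt, S.~Fishman, J.~Keating, O.~Agam, J.~Main and K.~M\"uller, \emph{Approach to ergodicity in quantum wave functions}, Phys. Rev. E \textbf{52} (1995), 5893--5903.

\bibitem[FP86]{FP86} M.~Feingold and A.~Peres, \emph{Distribution of matrix elements of chaotic systems}, Phys. Rev. A \textbf{34} (1986), 591--595.

\bibitem[For10]{For10} P.~J. Forrester, \emph{Log-gases and random matrices}, Princeton University Press, 2010.

\bibitem[GA04]{GA04} S.~Gnutzmann and A.~Altland, \emph{Universal spectral statistics in quantum graphs}, Phys. Rev. Lett. \textbf{93} (2004), 194101.

\bibitem[GKP10]{GKP10} S.~Gnutzmann, J.~P. Keating and F.~Piotet, \emph{Eigenfunction statistics on quantum graphs}, Ann. Physics \textbf{325} (2010), 2595--2640.

\bibitem[HSW07]{HSW07} J.~M. Harrison, U.~Smilansky and B.~Winn, \emph{Quantum graphs where back-scattering is prohibited}, J. Phys. A \textbf{40} (2007), 14181--14193.

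\bibitem[KoS99]{KS99} T.~Kottos and U.~Smilansky, \emph{Periodic orbit theory and spectral statistics for quantum graphs}, Ann. Physics \textbf{274} (1999), 76--124.

\bibitem[KR05]{KR05} P.~Kurlberg and Z.~Rudnick, \emph{On the distribution of matrix elements for the quantum cat map}, Ann. of Math. \textbf{161} (2005), 489--507.

\bibitem[KyS16]{KyS16} R.~Kyng and S.~Sachdeva, \emph{Approximate Gaussian elimination for Laplacians: fast, sparse, and simple}, Proc. 57th IEEE FOCS (2016), 573--582.

\bibitem[Llo69]{Llo69} P.~Lloyd, \emph{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. C \textbf{2} (1969), 1717--1725.

\bibitem[LS04]{LS04} W.~Luo and P.~Sarnak, \emph{Quantum variance for Hecke eigenforms}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{37} (2004), 769--799.

\bibitem[Non26]{Non26} S.~Nonnenmacher, \emph{Quantum ergodicity and semiclassical measures: mathematical results}, arXiv:2606.12098.

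\bibitem[PW14]{PW14} Z.~Pluha\v r and H.~A. Weidenm\"uller, \emph{Universal quantum graphs}, Phys. Rev. Lett. \textbf{112} (2014), 144102.

\bibitem[RS94]{RS94} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994), 195--213.

\bibitem[SZ19]{SZ19} P.~Sarnak and P.~Zhao, \emph{The quantum variance of the modular surface}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019), 1155--1200.

\bibitem[Sch06]{Sch06} R.~Schubert, \emph{Upper bounds on the rate of quantum ergodicity}, Ann. Henri Poincar\'e \textbf{7} (2006), 1085--1098.

\bibitem[Shn74]{Shn74} A.~I. Shnirelman, \emph{Ergodic properties of eigenfunctions}, Uspehi Mat. Nauk \textbf{29} (1974), no.~6, 181--182.

\bibitem[Tan01]{Tan01} G.~Tanner, \emph{Unitary-stochastic matrix ensembles and spectral statistics}, J. Phys. A \textbf{34} (2001), 8485--8500.

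\bibitem[Tro11]{Tro11} J.~A. Tropp, \emph{Freedman's inequality for matrix martingales}, Electron. Commun. Probab. \textbf{16} (2011), 262--270.

\bibitem[Zel87]{Zel87} S.~Zelditch, \emph{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. \textbf{55} (1987), 919--941.

\bibitem[Zel94]{Zel94} S.~Zelditch, \emph{On the rate of quantum ergodicity. I. Upper bounds}, Comm. Math. Phys. \textbf{160} (1994), 81--92.

\end{thebibliography}
}

\end{document}
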